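\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\theoremstyle{plain}
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\newtheorem{corollaryi}[theoremi]{Corollary}

\newcommand{\sC}{{\mathscr C}}
\newcommand{\sJ}{{\mathscr J}}
\newcommand{\sP}{{\mathscr P}}
\newcommand{\sQ}{{\mathscr Q}}
\newcommand{\sR}{{\mathscr R}}
\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Eb}{{\mathbb E}}
\newcommand{\rH}{{\rm H}}
\newcommand{\rI}{{\rm I}}
\newcommand{\Sh}{{\rm Sh}}
\newcommand{\tw}{{\rm tw}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}

\title[Entropy as a complete invariant]{Entropy, virtual cyclicity, and classification up to Shannon orbit equivalence}
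\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two free ergodic p.m.p.\ $\Zb$-actions are Shannon orbit equivalent if and only if their entropies are equal. This holds more generally for actions of infinite virtually cyclic groups, and it fails for every other infinite finitely generated amenable group. We also show that entropy is invariant under Shannon orbit equivalence across all non-locally-finite amenable groups, and that Shannon orbit equivalence is not transitive in general.
\end{abstract}

\maketitle

Two classical theorems frame the quantitative orbit equivalence theory of a single transformation. Dye showed that all free ergodic p.m.p.\ (probability-measure-preserving) $\Zb$-actions are orbit equivalent \cite{Dye59}, while Belinskaya showed that an orbit equivalence with integrable cocycles forces flip conjugacy \cite{Bel68}. Between these extremes lies Shannon orbit equivalence, introduced by Kerr and Li \cite{KerLi21}, in which the cocycles are only required to have finite Shannon entropy. Following Austin's work on the integrable case \cite{Aus16}, Kerr and Li proved that this relation preserves entropy for amenable groups that are neither locally finite nor virtually cyclic \cite{KerLi21}, and then for finitely generated virtually Abelian groups, including $\Zb$ \cite{KerLi24}.

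Since then there has been growing evidence that, for $\Zb$, little else is preserved. Carderi, Joseph, Le Ma\^{i}tre, and Tessera separated Shannon orbit equivalence from flip conjugacy \cite{CJLT23}, and O'Quinn showed that every ergodic transformation is Shannon orbit equivalent to a weakly mixing one \cite{OQu24}. Kerr and Li connected each odometer to the universal one \cite{KerLi24}, and Correia did the same for a larger class of rank-one systems \cite{Cor25}. Naryshkin and Petrakos then connected any two odometers \cite{NarPet25}, and Correia and Petrakos any two rank-one systems \cite{CorPet26}. Our main result is the full classification, for all values of the entropy in $[0,\infty]$.

\begin{theoremi}\label{T-complete}
Let $G$ and $H$ be infinite virtually cyclic groups. Two free ergodic p.m.p.\ actions $G\stackrel{\alpha}{\curvearrowright}(X,\mu)$ and $H\stackrel{\beta}{\curvearrowright}(Y,\nu)$ are Shannon orbit equivalent if and only if $h(\alpha)=h(\beta)$.
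\end{theoremi}

Thus an aperiodic ergodic transformation is Shannon orbit equivalent to every odometer if its entropy is zero, and to a Bernoulli shift otherwise. For rank-one systems the results of \cite{NarPet25,CorPet26} also give integrability bounds on the cocycles, which our method does not. An earlier relative of Theorem~\ref{T-complete} is the entropy equivalence in Rudolph's theory of restricted orbit equivalence \cite{Rud85,KamRud02}. That relation is also classified by entropy, but it is defined through the dynamical entropy of approximating rearrangements rather than the Shannon entropy of the cocycles.

The proof rests on a matching argument. Cut the orbits of two systems of entropy at most $\eta$ into blocks of length $n$, and label the blocks by their names. A greedy procedure pairs blocks with corresponding labels using displacements of entropy $O(\eta n+\log n)$. The cocycles see these displacements only at the ends of blocks, and so the cost is $O(\eta)+o(1)$. Austin's weak Pinsker theorem \cite{Aus18} lets us split off common Bernoulli factors, which cost nothing, so that successive matchings have summable costs. We take the limit in a space of joinings, in the spirit of Burton and Rothstein \cite{BurRot77} and of Kammeyer and Rudolph \cite{KamRud02}.

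We obtain the ``only if'' direction in greater generality. Kerr and Li left open the case of a virtually cyclic group paired with an arbitrary non-locally-finite amenable group \cite{KerLi24}. We settle it by replacing their use of commutativity with an estimate on shortest paths.

\begin{theoremi}\label{T-invariance}
Let $G$ and $H$ be countable amenable groups, neither of which is locally finite. Then Shannon orbit equivalent free p.m.p.\ actions of $G$ and $H$ have the same entropy.
\end{theoremi}

By a theorem of Vershik, this fails for infinite locally finite groups (see \cite{Ver95} and the introduction to \cite{KerLi21}). The hypothesis in Theorem~\ref{T-complete} is also sharp.

\begin{theoremi}\label{T-sharp}
Let $G$ be an infinite finitely generated amenable group that is not virtually cyclic. For every $h\in(0,\infty]$ there is a free ergodic p.m.p.\ action of $G$ with entropy $h$ that is not Shannon orbit equivalent to any Bernoulli action of any countable group.
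\end{theoremi}

So an infinite finitely generated amenable group has its free ergodic actions classified by entropy, up to Shannon orbit equivalence, exactly when it is virtually cyclic. The contrast also resolves the problem of transitivity, which was raised in \cite{KerLi24} and is recorded as open in \cite{CorPet26}.

\begin{corollaryi}\label{C-transitive}
Shannon orbit equivalence is transitive on free ergodic p.m.p.\ actions of infinite virtually cyclic groups. It is not transitive on the class of free ergodic p.m.p.\ actions of $\Zb$ and $\Zb^2$.
\end{corollaryi}

Section~\ref{S-prelim} collects notation and quoted results, and Section~\ref{S-invariance} proves Theorem~\ref{T-invariance}. Sections~\ref{S-couplings} and~\ref{S-cyclic} are devoted to Theorem~\ref{T-complete}, and Section~\ref{S-growth} to Theorem~\ref{T-sharp} and Corollary~\ref{C-transitive}.

\section{Preliminaries}\label{S-prelim}

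Groups are countable, probability spaces are standard, and logarithms are natural. For a countable disjoint family $\sP$ of measurable sets we put $\rH(\sP)=-\sum_{P\in\sP}\mu(P)\log\mu(P)$. This does not decrease when sets are subdivided, and it is at most $x\log(M/x)$ if $\sP$ has at most $M$ members, of total measure $x$. The entropy of a countably valued function is that of its partition into fibres, and $\rI$ denotes mutual information. We will use Shearer's inequality, also in conditional form: if every element of a finite set $L$ lies in at least $k$ of the finite sets $L_1,\dots,L_m$, then
\[
\rH((\xi_t)_{t\in L})\le \frac1k\sum_{i=1}^m\rH((\xi_t)_{t\in L_i}).
\]

For an action $\alpha$ of an amenable group $G$, a finite partition $\sP$, and a nonempty finite set $F\subseteq G$, write $\sP^F=\bigvee_{g\in F}g^{-1}\sP$. The number $h(\alpha,\sP)$ is the infimum of $\rH(\sP^F)/|F|$ over all $F$, and also its limit along any left F{\o}lner sequence. The entropy $h(\alpha)$ is the supremum over $\sP$. Bernoulli actions $G\curvearrowright B^G$ are written $(gb)(t)=b(tg)$.

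An orbit equivalence between free p.m.p.\ actions of $G$ and $H$ allows us to regard them as actions on one space $(X,\mu)$ with the same orbits. The cocycles $\kappa:G\times X\to H$ and $\bar\kappa:H\times X\to G$ are then determined by $gx=\kappa(g,x)x$ and $hx=\bar\kappa(h,x)x$. We call $\kappa$ \emph{Shannon} if $\rH(\kappa(g,\cdot))<\infty$ for all $g$, and we call the orbit equivalence Shannon if both cocycles are. The identity $\kappa(gg',x)=\kappa(g,g'x)\kappa(g',x)$ makes $g\mapsto\rH(\kappa(g,\cdot))$ subadditive, so it is enough to test a symmetric generating set.

We quote the following results, in which $G$ is an infinite amenable group.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F-hyp} The orbit relation of a free p.m.p.\ action of $G$ is, modulo a null set, an increasing union of Borel equivalence relations with finite classes. If the action is ergodic, the relation is isomorphic to eventual equality on $\{0,1\}^\Nb$ with the uniform product measure \cite{Dye59,OrnWei80}.
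\item\label{F-iso} Bernoulli actions of $G$ with the same entropy, finite or infinite, are conjugate \cite{OrnWei87}.
\item\label{F-wp} For every $\eps>0$, every free ergodic p.m.p.\ action of $G$ is conjugate to the product of a Bernoulli action and an action of entropy less than $\eps$ \cite{Aus18}.
\item\label{F-KL} If $G$ is neither locally finite nor virtually cyclic, and a free p.m.p.\ action $\alpha$ of $G$ is Shannon orbit equivalent to a free p.m.p.\ action $\beta$ of an amenable group, then $h(\alpha)\le h(\beta)$ \cite[Theorem~A]{KerLi21}.
\item\label{F-zero} $G$ has a free ergodic p.m.p.\ action of entropy zero \cite{DHZ19}.
\end{enumerate}

When $G$ is infinite and virtually cyclic, $a$ will denote a generator of a normal cyclic subgroup of finite index $d$, and $R$ a set of coset representatives containing $e$. We put
\[
I_n=\{e,a,\dots,a^{n-1}\},\qquad F_n=RI_n .
\]
Then $|F_n|=dn$ and $|F_nF_n^{-1}|\le 2d|F_n|$, and for each $g\in G$ the numbers $|gF_n\setminus F_n|$ are bounded in $n$.

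\section{Entropy invariance}\label{S-invariance}

In the two lemmas below, $G$ is infinite and virtually cyclic, $H$ is amenable, $\alpha$ and $\beta$ are free p.m.p.\ actions of $G$ and $H$ on $(X,\mu)$ with the same orbits, and $\kappa$ is Shannon. For a finite set $K\subseteq H$ let $b_{K,n}(x)$ be the number of $y\in F_nx$ with $Ky\not\subseteq F_nx$. Dominated convergence gives
\begin{equation}\label{E-folner}
\int b_{K,n}\,d\mu\le\sum_{h\in K}\sum_{t\in G}\mu(\{\bar\kappa(h,\cdot)=t\})\,|tF_n\setminus F_n|=o(n).
\end{equation}

\begin{lemma}\label{L-sublinear}
$\rH(\kappa(a^n,\cdot))=o(n)$.
\end{lemma}

\begin{proof}
Let $S$ be the symmetrization of $R\cup\{a\}$, and let $p$ be the average over $s\in S$ of the distributions of $\kappa(s,\cdot)$. The function $J(x)=-\sum_{s\in S}\log p(\kappa(s,x))$ has integral $|S|\rH(p)<\infty$. Let $K\subseteq H$ be finite and symmetric with $e\in K$, and let $u_K$ be the uniform distribution on $K$. Put $q=(p+u_K)/4$. As $q$ has mass $\frac12$, the sum of convolution powers $Q=\sum_{\ell\ge1}q^{*\ell}$ is a probability distribution on $H$.

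Fix $x$ and $n\ge2$. Join $y,y'\in F_nx$ by an edge if $y'\in Sy\cup Ky$. This graph is connected. Let $y_0,\dots,y_\ell$ be a shortest path from $x$ to $a^{n-1}x$. A vertex belongs to $Ky_i$ for at most three values of $i$, since otherwise the path could be shortened. Therefore
\[
\ell\le 3dn/|K|+b_{K,n}(x).
\]
Write $y_{i+1}=h_iy_i$ with $h_i\in H$. For both kinds of edge we have $-\log q(h_i)\le\log(4|K|)+J(y_i)$. Since the $y_i$ are distinct and $\kappa(a^{n-1},x)=h_{\ell-1}\cdots h_0$, we get
\[
-\log Q(\kappa(a^{n-1},x))\le \ell\log(4|K|^2)+\sum_{y\in F_nx}(J(y)-\log|K|)^+ .
\]
By Gibbs' inequality the integral of the left side is at least $\rH(\kappa(a^{n-1},\cdot))$. Using \eqref{E-folner} we obtain
\[
\limsup_{n\to\infty}\frac{\rH(\kappa(a^n,\cdot))}{dn}\le\frac{3\log(4|K|^2)}{|K|}+\int(J-\log|K|)^+\,d\mu .
\]
As $H$ is infinite, we can let $|K|\to\infty$.
\end{proof}

For ergodic actions the next inequality is due to Kerr and Li \cite{KerLi24}. We give a different proof, which needs no ergodicity.

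\begin{lemma}\label{L-ineq}
$h(\alpha)\le h(\beta)+\frac1d\rH(\kappa(a,\cdot))$.
\end{lemma}

\begin{proof}
Let $\sP$ be a finite partition, $K\subseteq H$ a nonempty finite set, and $\sQ$ the partition into fibres of $\kappa(a,\cdot)$. For a finite measure $m$ on $X$ of mass $|m|$, put $\Psi(m)=|m|\,\rH_{m/|m|}(\sP^K)$. This function is nonnegative, homogeneous, and concave, and hence superadditive and monotone.

On an atom $C$ of $\sQ^{I_n}$ the map $\kappa(\cdot,x)|_{I_n}$ does not depend on $x$. Call its image $L_C$. The partitions $\sP^{I_n}$ and $\sP^{L_C}$ agree on $C$, and the sets $Kh$ for $h\in K^{-1}L_C$ cover each element of $L_C$ exactly $|K|$ times. By Shearer's inequality,
\[
|K|\,\rH(\sP^{I_n}|\sQ^{I_n})\le\sum_C\sum_{h\in K^{-1}L_C}\Psi(h_*(\mu|_C))\le\Psi(m_n),
\]
where $m_n=\int\sum_{y\in K^{-1}I_nx}\delta_y\,d\mu(x)$. By \eqref{E-folner}, $m_n$ is dominated by the sum of $dn\mu$ and a measure of mass $o(n)$. Thus $\Psi(m_n)\le dn\rH(\sP^K)+o(n)$, and so
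\[
h(\alpha|_{\langle a\rangle},\sP)\le\rH(\sQ)+d\,\rH(\sP^K)/|K| .
\]
Take the infimum over $K$ and the supremum over $\sP$, and use the formula $h(\alpha|_{\langle a\rangle})=d\,h(\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-invariance}]
Call the actions $\alpha$ and $\beta$. By symmetry it suffices to show that $h(\alpha)\le h(\beta)$. This is \ref{F-KL} unless $G$ is virtually cyclic. In that case Lemma~\ref{L-ineq}, applied to $a^n$, gives $h(\alpha)\le h(\beta)+\rH(\kappa(a^n,\cdot))/(dn)$, and the last term tends to zero by Lemma~\ref{L-sublinear}.
\end{proof}

\section{Couplings}\label{S-couplings}

Let $G$ and $H$ be infinite groups with finite symmetric generating sets $S_G$ and $S_H$, acting freely and measure-preservingly on $(X,\mu)$ and $(Y,\nu)$. Passing to the free parts of shift models over a Cantor alphabet, we take $X$ and $Y$ to be zero-dimensional Polish spaces on which the actions are continuous and everywhere free.

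Let $\Omega$ be the Polish space of bijections $c:G\to H$ with $c(e)=e$, under pointwise convergence, and write $\bar c$ for the inverse of $c$. The group $G$ acts on $\Omega$ by $(gc)(t)=c(tg)c(g)^{-1}$. On $Z=X\times Y\times\Omega$ we define, for $z=(x,y,c)$,
\[
gz=(gx,c(g)y,gc)\quad(g\in G),\qquad hz=\bar c(h)z\quad(h\in H).
\]
These are continuous free actions with the same orbits. Writing $c_z$ for the third coordinate of $z$, their cocycles are $c_z(g)$ and $\bar c_z(h)$. The projection $\pi_X$ is $G$-equivariant and $\pi_Y$ is $H$-equivariant.

A \emph{coupling} is a $G$-invariant (equivalently, $H$-invariant) probability measure on $Z$ with marginals $\mu$ and $\nu$. The couplings form a Polish space $\sJ(X,Y)$ under weak convergence, that is, convergence on all clopen sets. For a coupling $\lambda$ and a Borel set $W\subseteq Z$ put
\[
\Sh(\lambda)=\sum_{s\in S_G}\rH_\lambda(c(s))+\sum_{s\in S_H}\rH_\lambda(\bar c(s)),\qquad
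\delta^X_\lambda(W)=\inf_{A\subseteq X}\lambda(W\Delta\pi_X^{-1}A),
\]
and define $\delta^Y_\lambda$ likewise. The infimum is the same over Borel sets and over clopen sets $A$. Hence $\lambda\mapsto\delta^X_\lambda(W)$ is upper semicontinuous for clopen $W$. The function $\Sh$ is lower semicontinuous by Fatou's lemma.

If $\delta_\lambda^X$ and $\delta_\lambda^Y$ vanish on a generating family of sets, then $\pi_X$ and $\pi_Y$ are measure isomorphisms and $\pi_Y\circ\pi_X^{-1}$ is an orbit equivalence. It is Shannon if $\Sh(\lambda)<\infty$. We will approach such a coupling in steps of the following kind.

For $\sC\subseteq\sJ(X,Y)$ and $\eta\ge0$, let $[\sC]_\eta$ be the set of couplings $\lambda$ with $\Sh(\lambda)<\infty$ for which there is a sequence $\{\lambda_j\}$ in $\sC$ such that
\begin{enumerate}[label=(\roman*)]
\item $\lambda_j\to\lambda$,
\item $\limsup_j\Sh(\lambda_j)\le\Sh(\lambda)+\eta$,
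\item $\delta^X_{\lambda_j}(W)\to0$ and $\delta^Y_{\lambda_j}(W)\to0$ for every clopen $W\subseteq Z$.
\end{enumerate}
Given (i), the clopen sets $W$ with $\delta^X_{\lambda_j}(W)\to0$ form an algebra which contains every clopen set that it approximates in $\lambda$-measure. So each half of (iii) need only be checked on a family of clopen sets that generates the Borel sets modulo $\lambda$-null sets. In particular, countably many sets suffice, and a diagonal argument gives
\begin{equation}\label{E-diagonal}
\lambda^i\in[\sC]_\eta,\quad\lambda^i\to\lambda,\quad\Sh(\lambda^i)\to\Sh(\lambda)<\infty\quad\Longrightarrow\quad\lambda\in[\sC]_\eta .
\end{equation}
Since the marginals are fixed, (i) and (iii) can equivalently be tested on the sets $A\times A'\times\Omega'$, where $A$ and $A'$ are Borel and $\Omega'$ is a cylinder set. Consequently these notions do not depend on the chosen topological models.

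We need two operations on couplings. For the first, let $B$ be a Cantor set with a probability measure $m$, possibly a point mass. The map
\[
B^G\times Z\ni(b,x,y,c)\longmapsto\big((b,x),(b\circ\bar c,y),c\big)
\]
is continuous, and it is $G$-equivariant because $(gb)\circ\overline{gc}=c(g)(b\circ\bar c)$. For each $c$ the distribution of $b\circ\bar c$ is $m^H$. The image $\lambda^B$ of $m^G\times\lambda$ therefore belongs to $\sJ(B^G\times X,B^H\times Y)$. Put $\sC^B=\{\lambda^B:\lambda\in\sC\}$.

\begin{lemma}\label{L-Bernoulli}
If $\lambda\in[\sC]_\eta$ then $\lambda^B\in[\sC^B]_\eta$.
\end{lemma}

\begin{proof}
The operation is continuous and preserves $\Sh$, which gives (i) and (ii). Modulo $\lambda^B$-null sets, the Borel sets are generated by the clopen sets depending only on $b$ together with those depending only on $(x,y,c)$. The first half of (iii) is trivial for the former and is inherited by the latter. The second half is symmetric.
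\end{proof}

For the second operation, call a Borel bijection $\varphi$ of $Z$ a \emph{rearrangement} if it has finite order and there are finite sets $K\subseteq G$ and $L\subseteq H$ with $\varphi z\in Kz\cap Lz$ for all $z$. We take $K$ and $L$ to be symmetric and to contain the identity. Write $\varphi z=u(z)z=v(z)z$ with $u(z)\in K$ and $v(z)=c_z(u(z))\in L$. Note that $\varphi$ preserves every coupling. Define $c^\varphi_z\in\Omega$ by $\varphi(gz)=c_z^\varphi(g)\varphi z$. Explicitly,
\begin{equation}\label{E-twist}
c_z^\varphi(g)=v(gz)c_z(g)v(z)^{-1},\qquad
\bar c^{\,\varphi}_z(h)=u(\varphi^{-1}h\varphi z)^{-1}\,\bar c_{\varphi z}(h)\,u(z).
\end{equation}
The map $\Theta_\varphi(z)=(\pi_Xz,\pi_Y\varphi z,c_z^\varphi)$ is $G$-equivariant, and so $\lambda^\varphi=(\Theta_\varphi)_*\lambda$ is a coupling whenever $\lambda$ is. Let $\sC^\tw$ be the set of all $\lambda^\varphi$ with $\lambda\in\sC$ and $\varphi$ a rearrangement.

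\begin{lemma}\label{L-twist}
If $\lambda\in[\sC]_\eta$ then $\lambda^\varphi\in[\sC^\tw]_\eta$ for every rearrangement $\varphi$.
\end{lemma}

\begin{proof}
We start with an observation. Let $(\xi_j,\zeta_j)$ be pairs of random elements of a countable group converging in distribution to $(\xi,\zeta)$, with $\zeta_j\in M\xi_jM$ for a fixed finite symmetric set $M$. Conditionally on either member of a pair, the other takes at most $|M|^2$ values. Dominated convergence then gives $\rH(\zeta_j|\xi_j)\to\rH(\zeta|\xi)$ and $\rH(\xi_j|\zeta_j)\to\rH(\xi|\zeta)$. So if $\xi_j$ and $\xi$ have finite entropy, then so do $\zeta_j$ and $\zeta$, and
\begin{equation}\label{E-difference}
\rH(\zeta_j)-\rH(\xi_j)\to\rH(\zeta)-\rH(\xi).
\end{equation}
By \eqref{E-twist} this applies to the pairs $(c_z(s),c_z^\varphi(s))$ and $(\bar c_{\varphi z}(s),\bar c_z^{\,\varphi}(s))$.

Suppose first that $u$ is continuous. Then $\varphi$ is a homeomorphism and $\Theta_\varphi$ is continuous. If $\{\lambda_j\}$ witnesses that $\lambda\in[\sC]_\eta$, then $\lambda_j^\varphi\to\lambda^\varphi$, and \eqref{E-difference} gives
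\[
\Sh(\lambda_j^\varphi)-\Sh(\lambda_j)\to\Sh(\lambda^\varphi)-\Sh(\lambda).
\]
For clopen $W$ the sets $\Theta_\varphi^{-1}W$ and $\varphi\Theta_\varphi^{-1}W$ are clopen, and
\[
\delta^X_{\lambda_j^\varphi}(W)=\delta^X_{\lambda_j}(\Theta_\varphi^{-1}W)\to0,\qquad
\delta^Y_{\lambda_j^\varphi}(W)=\delta^Y_{\lambda_j}(\varphi\Theta_\varphi^{-1}W)\to0 .
\]
Thus $\lambda^\varphi\in[\sC^\tw]_\eta$.

In general, let $k$ be the order of $\varphi$. Choose continuous maps $u_i:Z\to K$ with $\lambda(\{u_i\ne u\})\to0$, and put $\psi_iz=u_i(z)z$. Let $Z_i$ be the set of $z$ such that $\psi_i^kz=z$ and $\psi_i^{l+1}z\in L\psi_i^lz$ for $0\le l<k$. By freeness $Z_i$ is clopen. Moreover $\psi_i$ permutes $Z_i$, and $\lambda(Z_i)\to1$. Let $\varphi_i$ be $\psi_i$ on $Z_i$ and the identity elsewhere. Then $\varphi_i$ is a rearrangement of the kind already treated, with the same sets $K$ and $L$, and $\lambda(\{\varphi_i\ne\varphi\})\to0$. It follows that $\Theta_{\varphi_i}\to\Theta_\varphi$ in measure. Hence $\lambda^{\varphi_i}\to\lambda^\varphi$, and $\Sh(\lambda^{\varphi_i})\to\Sh(\lambda^\varphi)<\infty$ by \eqref{E-difference}. Now apply \eqref{E-diagonal}.
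\end{proof}

\section{Virtually cyclic groups}\label{S-cyclic}

Let $G$ and $H$ be infinite and virtually cyclic. By passing to powers we can choose $a\in G$ and $a'\in H$ generating normal subgroups of the same finite index $d$. Take coset representatives $r_1=e,\dots,r_d$ and $r_1'=e,\dots,r'_d$, and let $F_n\subseteq G$ and $F_n'\subseteq H$ be the corresponding F{\o}lner sets. Define $\theta\in\Omega$ by $\theta(r_ia^j)=r_i'(a')^j$. Then $\theta(F_n)=F'_n$. The cardinalities of the sets
\[
\partial F_n=\{g\in F_n:S_Gg\not\subseteq F_n\text{ or }S_H\theta(g)\not\subseteq F_n'\}
\]
are bounded by a constant $C_0$. We put $C=8C_0(|S_G|+|S_H|)$.

Since $a\theta=\theta$, the orbit $\Omega_0=G\theta$ has at most $d$ elements. If $g$ is uniform in $F_n$, then $g\theta$ has the uniform distribution $\omega$ on $\Omega_0$. For any two actions as in Section~\ref{S-couplings}, the measure $\rho=\mu\times\nu\times\omega$ is a coupling with $\Sh(\rho)<\infty$.

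We record a standard form of the Rokhlin lemma.

\begin{lemma}\label{L-Rokhlin}
Let $G\curvearrowright(X,\mu)$ be free, let $\sR$ be a finite partition, and let $n\in\Nb$ and $0<\eps<1$. There is a set $A\subseteq X$ such that the sets $gA$ for $g\in F_n$ are disjoint and $\mu(A\cap P)=(1-\eps)\mu(P)/|F_n|$ for all $P\in\sR$.
\end{lemma}

\begin{proof}
By \ref{F-hyp} there is a subrelation $E$ with finite classes such that $X'=\{x:F_nx\subseteq[x]_E\}$ satisfies $\mu(X'\cap P)\ge(1-\eps)\mu(P)$ for all $P\in\sR$. Select a point from each class in a Borel way, and let $\gamma(x)\in G$ carry the selected point of $[x]_E$ to $x$. For $i\in G/\langle a^n\rangle$ put $A_i=\{x\in X':\gamma(x)\in i\}$. Since $F_n$ is a transversal for $\langle a^n\rangle$, the sets $gA_i$ for $g\in F_n$ are disjoint. By Lyapunov's convexity theorem we can partition $X$ into $E$-invariant sets $X_i$, indexed by the cosets, each of which contains the fraction $1/|F_n|$ of every set $A_{i'}\cap P$. A suitable subset of $\bigcup_i(A_i\cap X_i)$ has the required properties.
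\end{proof}

The following lemma is the heart of the proof.

\begin{lemma}\label{L-key}
Suppose that the actions on $X$ and $Y$ are free and ergodic, with entropies at most $\eta<\infty$. Let $\tau\in\sJ(X,Y)$ be any coupling concentrated on $X\times Y\times\Omega_0$. Then $\rho\in[\{\tau\}^\tw]_{C\eta}$.
\end{lemma}

\begin{proof}
Fix finite clopen partitions $\sP$ of $X$ and $\sQ$ of $Y$. For each large $n$ we will construct a rearrangement $\varphi$ such that, as $n\to\infty$,
\begin{equation}\label{E-goal1}
\Sh(\tau^\varphi)\le\Sh(\rho)+C\eta+o(1),
\end{equation}
and, for every $W=P\times Q\times\Omega'$ with $P\in\sP$, $Q\in\sQ$, and $\Omega'$ a cylinder set,
\begin{equation}\label{E-goal2}
\tau^\varphi(W)\to\rho(W),\qquad\delta^X_{\tau^\varphi}(W)+\delta^Y_{\tau^\varphi}(W)\to0.
\end{equation}
A diagonal argument over increasing generating sequences of partitions then proves the lemma. We work modulo invariant $\tau$-null sets, on which $\varphi$ is taken to be the identity.

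(I) \emph{Matching the blocks.} Put $m=(1-1/n)/|F_n|$. Apply Lemma~\ref{L-Rokhlin} with $\eps=1/n$ to get a base $A\subseteq X$ for an $F_n$-tower and a base $A'\subseteq Y$ for an $F_n'$-tower. They have measure $m$ and are independent of $\sP^{F_n}$ and $\sQ^{F'_n}$, respectively. A \emph{label} is a pair $l=(P,Q)$ of nonnull atoms of these two partitions. Put $p_l=\mu(P)\nu(Q)$ and $m_l=mp_l$. Partition $A$ into sets $A_l\subseteq P$ and $A'$ into sets $A'_l\subseteq Q$, with $\mu(A_l)=\nu(A_l')=m_l$. Note that
\begin{equation}\label{E-labels}
m\rH(p)\le\frac{\rH(\sP^{F_n})+\rH(\sQ^{F'_n})}{|F_n|}\le2\eta+o(1).
\end{equation}

Fix $l$, and start with $V=\pi_X^{-1}A_l$ and $V'=\pi_Y^{-1}A'_l$. The actions of $G$ and $H$ on $(Z,\tau)$ have the same invariant $\sigma$-algebra. By the mean ergodic theorem and the ergodicity of $X$ and $Y$, the indicator functions of $V$ and $V'$ have the same conditional expectation $f$ on it, namely the constant $m_l$. For any two sets with a common conditional expectation $f$, the F{\o}lner averages of $\tau(V\cap t^{-1}V')$ over $t\in G$ converge to $\int f^2\,d\tau\ge\tau(V)^2$. So there is a $t\in G$ with $\tau(V\cap t^{-1}V')\ge\tau(V)^2/2$. Remove $V\cap t^{-1}V'$ from $V$, and its image under $t$ from $V'$. The remaining sets again have a common conditional expectation, and so we can repeat this as long as $\tau(V)>m_l/n$. The process stops after at most $2n^2/m_l$ steps.

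Doing this for all labels yields a set $A_*\subseteq\pi_X^{-1}A$ with $\tau(A_*)\ge(1-1/n)m$ and a map $t:A_*\to G$ with the following properties. The map $z\mapsto t(z)z$ is injective and sends $A_*\cap\pi_X^{-1}A_l$ into $\pi_Y^{-1}A'_l$, and on $A_*\cap\pi_X^{-1}A_l$ the map $t$ takes at most $2n^2/m_l$ values. Define an injection on $F_nA_*$ by
\begin{equation}\label{E-phi}
\varphi(gz)=\theta(g)\,t(z)z\qquad(g\in F_n,\ z\in A_*).
\end{equation}
We call the sets $F_nz$ for $z\in A_*$ \emph{blocks}.

(II) \emph{Completing the bijection.} Since $\Omega_0$ is finite, there is a finite set $K\subseteq G$ with $F_nz\cup\varphi(F_nz)\subseteq Kz$ for all $z\in A_*$. Take an $F_N$-tower in $Z$ of measure $1-1/N$, with base $E$, and call the sets $F_Nz$ for $z\in E$ \emph{columns}. If $N$ is large enough, we can shrink $A_*$ so that $\tau(A_*)\ge(1-2/n)m$ and, for every $z\in A_*$, the set $Kz$ lies in a single column. We retain \eqref{E-phi} only on $D=F_nA_*$, which has measure at least $1-3/n$.

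Let $V$ and $V'$ now be the complements of $D$ and $\varphi D$ in the tower. They meet the column over $z\in E$ in the same number $r(z)$ of points. By the Cauchy--Schwarz inequality,
\[
\sum_{t\in F_NF_N^{-1}}\tau(\{z\in V:tz\in V'\text{ and $z,tz$ lie in one column}\})=\int_Er^2\,d\tau\ge|F_N|\tau(V)^2 .
\]
So the largest summand is at least $\tau(V)^2/(2d)$. Choose a $t$ attaining it, define $\varphi z=tz$ on the corresponding set, remove that set from $V$ and its image from $V'$, and repeat. No $t$ is used twice, so $V$ is exhausted after finitely many steps. Let $\varphi$ be the identity off the tower. Then $\varphi$ permutes each column, and it is a rearrangement because $\Omega_0$ is finite.

Let $V_k$ be the set removed at step $k$, put $q_k=\tau(V_k)$, and put $R_k=\sum_{i>k}q_i$. The inequality $R_k-R_{k+1}\ge R_k^2/(2d)$ shows that $1/R_k$ increases by at least $1/(2d)$ at each step, so that $R_k\le2d/k$. The sequence $q_k$ is nonincreasing, and hence $\lceil k/2\rceil q_k\le R_{\lfloor k/2\rfloor}$. Therefore $q_k\le\min\{3/n,16d/k^2\}$, and dominated convergence gives
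\begin{equation}\label{E-leftover}
\sum_k-q_k\log q_k=o(1)\quad\text{as }n\to\infty,
\end{equation}
regardless of how $N$ was chosen.

(III) \emph{The entropy estimate.} Put $D^\circ=(F_n\setminus\partial F_n)A_*$, whose measure tends to $1$. Write $\varphi z=u(z)z$ with $u(z)\in G$. Let $w(z)=(u(z),c_z)$ for $z\notin D^\circ$, and let $w$ take a special value $*$ on $D^\circ$.

For $g\in\partial F_n$ and $z\in A_*$, the value $w(gz)$ is determined by $g$, $t(z)$, and $c_z\in\Omega_0$. So on the set $g(A_*\cap\pi_X^{-1}A_l)$, which has measure at most $m_l$, the function $w$ takes at most $2dn^2/m_l$ values. By \eqref{E-labels}, the contribution of $gA_*$ to $\rH(w)$ is at most
\[
\sum_lm_l\log\frac{2dn^2}{m_l^2}=2m\rH(p)+m\log\frac{2dn^2}{m^2}\le4\eta+o(1).
\]
On each $V_k$, and off the tower, $w$ takes at most $d$ values. By \eqref{E-leftover} these sets contribute $o(1)$ in total, as does $D^\circ$. Hence
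\begin{equation}\label{E-w}
\rH(w)\le4C_0\eta+o(1).
\end{equation}

Put $\xi(z)=g\theta$ for $z\in gA_*$ and $g\in F_n$, and put $\xi(z)=\theta$ off $D$. The distribution of $\xi$ tends to $\omega$. By \eqref{E-phi},
\begin{equation}\label{E-agree}
c_z^\varphi\text{ and }\xi(z)\text{ agree on }F_ng^{-1}\quad\text{for }z\in gA_* .
\end{equation}
Let $s\in S_G$ and $z'=sz$. If $z$ or $z'$ belongs to $D^\circ$, then the two points lie in one block and $c^\varphi_z(s)=\xi(z)(s)$. Otherwise \eqref{E-twist} expresses $c_z^\varphi(s)$ in terms of $w(z)$ and $w(z')$. In all cases $c_z^\varphi(s)$ is a function of $\xi(z)(s)$, $w(z)$, and $w(z')$, and so
\[
\rH(c^\varphi(s))\le\rH_\rho(c(s))+2\rH(w)+o(1).
\]
For $s\in S_H$ we argue in the same way with $z'=\varphi^{-1}s\varphi z$. If $z$ or $z'$ belongs to $D^\circ$, then they lie in one block and $\bar c_z^{\,\varphi}(s)=\overline{\xi(z)}(s)$. Otherwise $w(z)$ and $w(z')$ determine $\bar c^{\,\varphi}_z(s)$, by \eqref{E-twist} and the identity $c_{\varphi z}=u(z)c_z$. Summing over the generators and using \eqref{E-w} gives \eqref{E-goal1}.

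(IV) \emph{The approximation.} To $z\in D$ attach the pair $(g,l)$ for which $\pi_Xz\in gA_l$. Then also $\pi_Y\varphi z\in\theta(g)A'_l$, so this pair can be read from either one of the first two coordinates of $\Theta_\varphi(z)$. The set of $z\in D$ with a given pair has measure at most $p_l/|F_n|$. Since $\tau(D)\to1$, the distribution of $(g,l)$ is within $o(1)$ in total variation of the product of the uniform distribution on $F_n$ with $p$.

The pair $(g,l)$ determines the $\sP$-atom of $\pi_Xz$, the $\sQ$-atom of $\pi_Y\varphi z$, and $\xi(z)=g\theta$. Under the product distribution just mentioned, these three variables are independent, with distributions given by $\mu$, $\nu$, and $\omega$. Finally, \eqref{E-agree} shows that $c_z^\varphi$ and $\xi(z)$ agree on any fixed finite subset of $G$ with probability tending to $1$. This proves both parts of \eqref{E-goal2}.
\end{proof}

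\begin{proof}[Proof of Theorem~\ref{T-complete}]
One direction is contained in Theorem~\ref{T-invariance}. For the other, suppose that $h(\alpha)=h(\beta)=\eta_0$. We first construct splittings
\begin{equation}\label{E-split}
X_{k-1}\cong B_k^G\times X_k,\qquad Y_{k-1}\cong B_k^H\times Y_k\qquad(k\ge1),
\end{equation}
where $X_0=X$ and $Y_0=Y$, the actions on $X_k$ and $Y_k$ are free and ergodic with the same entropy $\eta_k$, and $\sum_{k\ge1}\eta_k<\infty$.

If $\eta_0=0$, take the measure on every $B_k$ to be a point mass. Otherwise choose any summable sequence with $\eta_0>\eta_1>\eta_2>\dots>0$, and let $B_k$ have Shannon entropy $\eta_{k-1}-\eta_k$. By \ref{F-wp}, $X_{k-1}$ is the product of a Bernoulli action and an action $X'$ of entropy less than $\eta_k$. By \ref{F-iso}, this Bernoulli action is the product of $B_k^G$ and a Bernoulli action of entropy $\eta_k-h(X')>0$. Let $X_k$ be the product of the latter with $X'$. It is free, since nontrivial Bernoulli actions of infinite groups are free, and it is ergodic, being a factor of $X$. Construct $Y_k$ in the same way.

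Let $\rho_k\in\sJ(X_k,Y_k)$ be the product of the two given measures with $\omega$. Using \eqref{E-split}, define sets $\sC_{i,k}\subseteq\sJ(X_i,Y_i)$ for $0\le i\le k$ by
\[
\sC_{k,k}=\{\rho_k\},\qquad\sC_{i-1,k}=\big(\sC_{i,k}^{B_i}\big)^\tw .
\]
For $k\ge1$, Lemma~\ref{L-key} with $\tau=\rho_{k+1}^{B_{k+1}}$ gives $\sC_{k,k}\subseteq[\sC_{k,k+1}]_{C\eta_k}$. By Lemmas~\ref{L-Bernoulli} and~\ref{L-twist} and downward induction on $i$, we have $\sC_{i,k}\subseteq[\sC_{i,k+1}]_{C\eta_k}$ for all $i\le k$. In particular,
\begin{equation}\label{E-step}
\sC_{0,k}\subseteq[\sC_{0,k+1}]_{C\eta_k}\qquad(k\ge1).
\end{equation}

Fix $\eps>0$, a complete compatible metric on $\sJ(X,Y)$, and clopen sets $W_1,W_2,\dots$ generating the Borel sets of $Z$. Start with $\lambda_1=\rho_1^{B_1}\in\sC_{0,1}$ and $O_1=\sJ(X,Y)$. Given an open set $O_k$ and $\lambda_k\in\sC_{0,k}\cap O_k$, use \eqref{E-step} to choose $\lambda_{k+1}\in\sC_{0,k+1}\cap O_k$ such that
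\[
\Sh(\lambda_{k+1})\le\Sh(\lambda_k)+C\eta_k+\eps2^{-k},\qquad
\max_{i\le k}\big(\delta^X_{\lambda_{k+1}}(W_i)+\delta^Y_{\lambda_{k+1}}(W_i)\big)<\frac1k .
\]
By upper semicontinuity, the second inequality persists on an open neighbourhood $O_{k+1}$ of $\lambda_{k+1}$. We take $O_{k+1}$ to have diameter less than $1/k$ and closure contained in $O_k$.

The couplings $\lambda_k$ converge to some $\lambda\in\bigcap_kO_k$. Then $\delta_\lambda^X(W_i)=\delta^Y_\lambda(W_i)=0$ for all $i$, and lower semicontinuity gives
\begin{equation}\label{E-final}
\Sh(\lambda)\le\Sh(\rho_1)+C\sum_{k\ge1}\eta_k+\eps<\infty .
\end{equation}
Thus $\pi_Y\circ\pi_X^{-1}$ is a Shannon orbit equivalence.
\end{proof}

\begin{remark}
When $G=H$ we can take $\theta$ to be the identity, so that $\Sh(\rho_1)=0$. Then \eqref{E-final} shows that the cocycles can be chosen to have arbitrarily small Shannon entropy on the generators.
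\end{remark}

\section{Groups of superlinear growth}\label{S-growth}

Let $G$ be an infinite finitely generated amenable group that is not virtually cyclic. Fix a finite symmetric generating set $S$, and let $B(r)$ be the ball of radius $r$ about $e$ in the Cayley graph with edges $\{g,sg\}$. Then $|B(r)|/r\to\infty$ \cite{WilDri84}. We can find arbitrarily invariant F{\o}lner sets that are connected and contain any given ball: pass to a component of a F{\o}lner set with least boundary ratio, translate it on the right so that it contains $e$, and multiply it on the left by the ball.

We will build an action in which much information is repeated on pairs of distant subsets of an orbit, and in which those subsets can be located cheaply under any Shannon cocycle. The independence in a Bernoulli action is incompatible with this.

Let $G\curvearrowright(X_0,\mu_0)$ be any free ergodic action of entropy zero, as provided by \ref{F-zero}. By \ref{F-hyp} we may assume that $X_0=\{0,1\}^\Nb$, that $\mu_0$ is the uniform product measure, and that the orbits are the classes of eventual equality. For each finite $F\subseteq G$, the probability that the $j$th coordinate is constant on $Fx$ then tends to $1$ as $j\to\infty$.

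For $k\ge1$ choose $r_k\in\Nb$ with $(4r_k+1)/|B(r_k)|\le4^{-k}$. We recursively choose integers $0=j_0<j_1<j_2<\cdots$, no two of them consecutive, and connected finite sets $F_0\subseteq F_1\subseteq\cdots$. (The notation $F_k$ of the previous sections is no longer in force.) Let $F_0$ be a ball with at least $4(2r_1+3)$ elements. Given $F_{k-1}$ and a candidate for $j_k$, put
\[
A_{k,i}=\{x:y_{j_k}=i\text{ for all }y\in F_{k-1}F_{k-1}^{-1}x\},\qquad A_k=A_{k,0}\cup A_{k,1}.
\]
Choose $j_k$ so large that
\begin{enumerate}[label=(\alph*)]
\item $\mu_0(A_k)\ge1-2^{-k}/100$ and $\rH(\{A_k,X_0\setminus A_k\}^{F_{k-1}})\le1$.
\end{enumerate}
For $\sigma\in\{0,1\}^k$ put $A_\sigma=\bigcap_{i\le k}A_{i,\sigma_i}$, with $A_\emptyset=X_0$. Let $U_k$ be the involution that flips the coordinate $j_k$, and write $U_kx=u_k(x)x$ with $u_k(x)\in G$. Take a finite set $D_k\subseteq G$ with $\mu_0(\{u_k\in D_k\})\ge0.99$. Let $\sP_k$ be the finite partition generated by the sets $A_\sigma$ for $\sigma\in\{0,1\}^k$ and the sets $\{u_k=t\}$ for $t\in D_k$. Take $R_k$ with $F_{k-1}\subseteq B(R_k)$. Since $X_0$ has entropy zero, we can choose $F_k$ so that
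\begin{enumerate}[label=(\alph*),start=2]
\item $|F_k|\ge4^{k+1}(2r_{k+1}+3)$ and $|B(r_k+R_k)F_k|\le(1+2^{-k})|F_k|$,
\item $\rH(\sP_k^{F_k})\le2^{-k}|F_k|$ and $|\{g\in F_k:D_kg\subseteq F_k\}|\ge0.99|F_k|$.
\end{enumerate}

Let $\Lambda$ be the group generated by the $U_k$. For $x\in X_0$ write $g\sim_xg'$ if $g'x\in\Lambda gx$. Let $X_1=X_0\times[0,1]^G$ carry the diagonal action and the following invariant measure: $x$ has distribution $\mu_0$ and, given $x$, the function $\zeta\in[0,1]^G$ is constant on each $\sim_x$-class, with independent uniform values on different classes.

\begin{lemma}\label{L-X1}
The action on $X_1$ is free and ergodic and has entropy zero.
\end{lemma}

\begin{proof}
Freeness is inherited from $X_0$. The $\Lambda$-orbits are infinite, and so the expected number of $\sim_x$-classes meeting a F{\o}lner set $F$ is $o(|F|)$. Every finite-valued function of $\zeta(e)$ therefore has entropy zero relative to $X_0$, and so $X_1$ has entropy zero.

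For $j\notin\{j_1,j_2,\dots\}$, flipping the $j$th coordinate is a piecewise $G$-translation of $X_0$, and so it lifts to a measure-preserving map $V_j$ of $X_1$. Let $\psi$ be a bounded function of $x$ and $\zeta|_F$, where $F$ is finite, with $\Eb(\psi|X_0)=0$. With probability tending to $1$ as $j\to\infty$, the $j$th coordinate is constant on $Fx$ and on $FV_jx$, with opposite values. In that case no $\Lambda$-orbit meets both sets. Hence $\int\psi\cdot(\psi\circ V_j)\to0$. By approximation this holds for every $\psi\in L^2$ with $\Eb(\psi|X_0)=0$. It follows that invariant functions are $X_0$-measurable, and hence constant.
\end{proof}

Now let $G\curvearrowright(X,\mu)$ be a p.m.p.\ extension of $X_1$, and let $\pi:X\to X_0$ be the resulting factor map. We pull back sets and functions to $X$ without changing notation. Suppose that a group $H$ acts freely on $X$ with the same orbits and that the cocycle $\kappa:G\times X\to H$ is Shannon. Put $\kappa_\sigma(g,x)=\kappa(g,x)$ if $gx\in A_\sigma$, and $\kappa_\sigma(g,x)=*$ otherwise. Put
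\[
\Phi_\sigma(F)=\rH\big((\kappa_\sigma(g,\cdot))_{g\in F}\big),\qquad
e_k=\frac1{|F_k|}\sum_{\sigma\in\{0,1\}^k}\Phi_\sigma(F_k).
\]
The next lemma uses the sparse trees of Austin \cite{Aus16} and Kerr--Li \cite{KerLi21}.

\begin{lemma}\label{L-locate}
$e_\infty:=\sup_ke_k<\infty$.
\end{lemma}

\begin{proof}
Put $h_0=\max_{s\in S}\rH(\kappa(s,\cdot))$, so that $\rH(\kappa(g,\cdot))\le rh_0$ for $g\in B(r)$. Fix $k\ge1$, and write $F=F_{k-1}$ and $r=r_k$.

Let $\sigma\in\{0,1\}^{k-1}$ and $i\in\{0,1\}$. If $gx\in A_{k,i}$ for some $g\in F$, then $(\pi x)_{j_k}=i$. So the tuple $(\kappa_{\sigma i}(g,x))_{g\in F}$ consists only of $*$'s unless $(\pi x)_{j_k}=i$. On that event it is determined by the tuple $\Pi(x)=(\kappa_\sigma(g,x),1_{A_k}(gx))_{g\in F}$. Therefore $\Phi_{\sigma i}(F)\le\log2+\frac12\rH(\Pi\,|\,(\pi x)_{j_k}=i)$. Adding over $i$ and using (a),
\begin{equation}\label{E-splitting}
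\Phi_{\sigma0}(F)+\Phi_{\sigma1}(F)\le2\log2+\rH(\Pi)\le\Phi_\sigma(F)+3 .
\end{equation}

Next, the set $E=B(R_k)F_k$ is connected. Let $N\subseteq E$ be a maximal set containing $e$ for which the balls $B(r)t$, $t\in N$, are disjoint. Then $|N|\le|B(r)E|/|B(r)|$, and every element of $E$ is within distance $2r$ of $N$. So $N$ is spanned by a tree whose edges have length at most $4r+1$. By the cocycle identity, the tuple $\Gamma=(\kappa(t,\cdot))_{t\in N}$ satisfies
\[
\rH(\Gamma)\le(4r+1)h_0|N|\le4^{-k}h_0|B(r)E|,\qquad\rH(\kappa(g,\cdot)\,|\,\Gamma)\le2rh_0\quad(g\in E).
\]
Let $\sigma\in\{0,1\}^k$. The tuple $(\kappa_\sigma(t,x))_{t\in Fg}$ is determined by $\kappa(g,x)$ and $(\kappa_\sigma(t,gx))_{t\in F}$. The sets $Fg$ for $g\in E$ cover each element of $F_k$ exactly $|F|$ times. Shearer's inequality, conditional on $\Gamma$, together with (b) gives
\[
\Phi_\sigma(F_k)\le\rH(\Gamma)+\frac{|E|}{|F|}\big(\Phi_\sigma(F)+2rh_0\big)\le(1+2^{-k})|F_k|\Big(\frac{\Phi_\sigma(F)}{|F|}+2\cdot4^{-k}h_0\Big).
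\]
Summing over $\sigma$ and using \eqref{E-splitting}, we obtain
\[
e_k\le(1+2^{-k})\big(e_{k-1}+2^{-k}(1+2h_0)\big).
\]
Since $e_0<\infty$, the sequence is bounded.
\end{proof}

\begin{lemma}\label{L-notBernoulli}
The action of $H$ on $X$ is not Bernoulli.
\end{lemma}

\begin{proof}
Suppose that $X=B^H$ with a product measure and the shift action. The group $H$ is amenable, since it has a free p.m.p.\ action with hyperfinite orbit relation. Choose $q\in\Nb$ with
\begin{equation}\label{E-q}
\tfrac1{10}\log q>4e_\infty+6,
\end{equation}
and let $f=\lceil q\zeta(e)\rceil:X\to\{1,\dots,q\}$. Take a nonempty finite set $K\subseteq H$ and a function $\tilde f:X\to\{1,\dots,q\}$ depending only on $x|_K$ such that $\mu(\{\tilde f\ne f\})\le0.03$. Note that $\tilde f(gx)$ depends only on $\kappa(g,x)$ and the restriction of $x$ to $K\kappa(g,x)$.

Independently of $x$, take independent standard Gaussian variables $(\gamma_h)_{h\in H}$. Let $\chi(h)$ be the sign of $\sum_{t\in L}\gamma_{th}$, where $L\subseteq H$ is a right F{\o}lner set so invariant that $\chi$ is constant on $K$ with probability at least $0.9$. Put $K'=(LK)^{-1}LK$. If $h'h^{-1}\notin K'$, then $\chi|_{Kh}$ and $\chi|_{Kh'}$ are independent. So with probability at least $0.45^2>\frac15$ the function $\chi$ is positive on $Kh$ and negative on $Kh'$.

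For given $x$ and $h\in H$, we have $\kappa(u_k(x),x)=h$ for at most one $k$. We can therefore fix a $k$ such that
\begin{equation}\label{E-far}
\mu(\{x:\kappa(u_k(x),x)\in K'\})\le0.1 .
\end{equation}
For $\sigma\in\{0,1\}^k$ let $\sigma'$ be obtained by flipping the last entry. For $g\in G$ put $g'=u_k(gx)g$, so that $g\sim_{\pi x}g'$ and $f(gx)=f(g'x)$. If $x\in\bigcap_{i>k}A_i$, put
\[
W_\sigma=\{g\in F_k:u_k(gx)\in D_k,\ g'\in F_k,\ gx\in A_\sigma,\ g'x\in A_{\sigma'}\},
\]
and otherwise put $W_\sigma=\emptyset$. These random sets depend only on $\pi x$ and are pairwise disjoint. By (a), (c), and the choice of $D_k$, we have $\sum_\sigma\Eb|W_\sigma|\ge0.9|F_k|$.

The points $g\pi x$ for $g\in W_\sigma$ agree in every coordinate $j_i$. For $i\le k$ this is because they lie in $A_\sigma$, and for $i>k$ it is because $x\in A_i$. They thus lie in distinct $\Lambda$-orbits. Given $\pi x$, the values $f(gx)$ for $g\in W_\sigma$ are consequently independent and uniform.

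Let $\Gamma_\sigma$ record the $\sP_k^{F_k}$-atom of $x$, whether $x\in\bigcap_{i>k}A_i$, and the values of $\kappa_\sigma(g,x)$ and $\kappa_{\sigma'}(g,x)$ for $g\in F_k$. It determines $W_\sigma$ and, for $g\in W_\sigma$, the elements $g'$, $\kappa(g,x)$, and $\kappa(g',x)$. By (b) and (c),
\begin{equation}\label{E-Gamma}
\sum_\sigma\rH(\Gamma_\sigma)\le(2+2e_\infty)|F_k| .
\end{equation}
Let $M_\sigma$ be the set of $g\in W_\sigma$ such that $\chi$ is positive on $K\kappa(g,x)$ and negative on $K\kappa(g',x)$. It is determined by $(\chi,\Gamma_\sigma)$. By \eqref{E-far},
\begin{equation}\label{E-M}
\sum_\sigma\Eb|M_\sigma|\ge\tfrac15(0.9-0.1)|F_k|=0.16|F_k| .
\end{equation}

Fix $\sigma$ and omit it from the notation. Consider the tuples
\[
b=(f(gx))_{g\in M},\qquad b_+=(\tilde f(gx))_{g\in M},\qquad b_-=(\tilde f(g'x))_{g\in M}.
\]
The independence of the values of $f$ on $W$ gives
\[
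\Eb|W|\log q=\rH\big((f(gx))_{g\in W}\,\big|\,\pi,\chi\big)\le\rH(\Gamma)+\rH(b\,|\,\chi,\Gamma)+\Eb|W\setminus M|\log q .
\]
We also have
\[
\rH(b\,|\,\chi,\Gamma)\le\rI(b_+;b_-\,|\,\chi,\Gamma)+\rH(b\,|\,b_+,\chi,\Gamma)+\rH(b\,|\,b_-,\chi,\Gamma).
\]
Let $x_+$ and $x_-$ be the restrictions of $x$ to $\{\chi>0\}$ and $\{\chi<0\}$. They are independent given $\chi$, and $b_\pm$ is a function of $(x_\pm,\chi,\Gamma)$. Hence
\[
\rI(b_+;b_-\,|\,\chi,\Gamma)\le\rI(x_+;x_-\,|\,\chi)+\rH(\Gamma)=\rH(\Gamma).
\]
Let $n_\pm$ be the number of entries in which $b_\pm$ differs from $b$. Specifying these entries and their correct values shows that
\[
\rH(b\,|\,b_\pm,\chi,\Gamma)\le\Eb|M|\log2+\Eb n_\pm\log q.
\]
Combining the last four displays,
\[
\Eb|M|\log q\le2\rH(\Gamma)+2\,\Eb|M|\log2+\Eb(n_++n_-)\log q .
\]
Now sum over $\sigma$. The sets $M_\sigma$ are disjoint subsets of $F_k$, and $g\mapsto g'$ maps their union injectively into $F_k$. So the terms $\Eb(n_++n_-)$ add up to at most $0.06|F_k|$. With \eqref{E-Gamma} and \eqref{E-M} we get $\frac1{10}\log q\le4+4e_\infty+2\log2$, contradicting \eqref{E-q}.
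\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-sharp}]
Take the product of $X_1$ with a Bernoulli action of entropy $h$. By Lemma~\ref{L-X1} it is free and ergodic and has entropy $h$. By Lemma~\ref{L-notBernoulli} it is not Shannon orbit equivalent to a Bernoulli action.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C-transitive}]
The first assertion follows from Theorem~\ref{T-complete}. For the second, take $G=\Zb^2$ and let $X_0$ be the product of two dyadic odometers. Interleaving digits gives a Shannon orbit equivalence between $X_0$ and a $\Zb$-odometer (see \cite{DKLT22} and the final remark of \cite{KerLi24}). Let $\alpha$ be the action from Theorem~\ref{T-sharp} with $h=\log2$, built over this $X_0$.

Since $\alpha$ is an extension of $X_0$, pulling back the cocycles yields a free ergodic $\Zb$-action $\gamma$ with the same orbits which is Shannon orbit equivalent to $\alpha$. Theorem~\ref{T-invariance} gives $h(\gamma)=\log2$. By Theorem~\ref{T-complete}, $\gamma$ is Shannon orbit equivalent to the Bernoulli shift of entropy $\log2$. The action $\alpha$ is not.
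\end{proof}

Theorem~\ref{T-sharp} does not address entropy zero, and our arguments leave open the classification problem for groups that are not finitely generated. In particular we ask the following.

\begin{question}
Is entropy a complete invariant for Shannon orbit equivalence of free ergodic p.m.p.\ actions of $\mathbb Q$?
\end{question}

\end{document}
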